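\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}

\title[Pure point spectrum on asymptotically Euclidean surfaces]{Pure point spectrum for asymptotically Euclidean surfaces with almost quadratic curvature decay}
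\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g$ be a Riemannian metric on the plane which converges to the Euclidean metric at infinity. If $g$ approaches its limit like a symbol of negative order, so that its curvature is $O(r^{-2-\ep})$, then the Laplacian $\Delta_g$ has purely absolutely continuous spectrum. We show that on the other side of quadratic decay there need be no continuous spectrum at all. For each $\ep>0$ we construct an asymptotically Euclidean metric with curvature $O(r^{-2+\ep})$ such that $L^2$ has an orthonormal basis of rapidly decreasing eigenfunctions of $\Delta_g$. The eigenvalues are dense in $[0,\infty)$, and no wave on this surface radiates to infinity.
\end{abstract}

\maketitle
\tableofcontents

\part{Introduction}

\section{Overview}

This paper concerns the spectral type of the Laplacian on complete surfaces which look like the plane at infinity. We identify $\RR^2$ with $\CC$, write $z=re^{i\theta}$ and $\ang z=(1+r^2)^{1/2}$, and let $g_0$ be the Euclidean metric. For a smooth metric $g$ converging to $g_0$ at infinity, $\Delta_g$ denotes the nonnegative Laplacian, acting on $L^2(\RR^2,dg)$.

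Scattering theory for $\Delta_g$ is usually developed under the long range hypothesis
\begin{equation}\label{long-range}
|g-g_0|\leq C\ang z^{-\delta},\qquad |\pa g|^2+|\pa^2g|\leq C\ang z^{-2-\ep},\qquad \delta,\ep>0,
\end{equation}
which makes the curvature decay faster than quadratically. The spectrum is then purely absolutely continuous, by Mourre theory \cite{Mourre} and the absence of positive eigenvalues \cite{KT}. It is known that slower decay of the curvature allows eigenvalues, even a dense set of them, to be embedded in the absolutely continuous spectrum \cite{JL1}. The question we address is whether the continuous spectrum itself must survive, and if not, how much decay is needed to protect it.

Our main result is that it can disappear entirely as soon as the sign of $\ep$ in \eqref{long-range} is reversed.

\begin{theorem}\label{main}
For every $\ep>0$ there are constants $C,\delta>0$ and a smooth Riemannian metric $g$ on $\RR^2$ satisfying
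\begin{equation}\label{bounds}
|g-g_0|\leq C\ang z^{-\delta},\qquad |\pa g|^2+|\pa^2g|\leq C\ang z^{-2+\ep},
\end{equation}
such that $L^2(\RR^2,dg)$ has an orthonormal basis of eigenfunctions of $\Delta_g$. The eigenvalues are dense in $[0,\infty)$, and every eigenfunction is $O(\ang z^{-m})$ for all $m$.
\end{theorem}

Such a surface is complete and bi-Lipschitz to the plane, its tangent cone at infinity is the plane, and its Gauss curvature is $O(r^{-2+\ep})$. Thus $2$ is the critical exponent of curvature decay for the existence of \emph{any} continuous spectrum. In terms of wave propagation we have

\begin{corollary}\label{waves}
On the surface of Theorem~\ref{main}, let $u$ be a finite energy solution of $\pa_t^2u+\Delta_gu=0$. Then
$$
\lim_{R\to\infty}\ \sup_{t\in\RR}\int_{r>R}\big(|\pa_tu|^2+|du|_g^2\big)\,dg=0 .
$$
Likewise $\sup_t\|e^{-it\Delta_g}f\|_{L^2(r>R)}\to0$ as $R\to\infty$, for every $f\in L^2$.
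\end{corollary}

The construction is two-dimensional. We do not decide what happens in higher dimensions, or when the curvature is $O(r^{-2})$ with a large constant.

\medskip

Most earlier work on asymptotically flat manifolds gives conditions which exclude eigenvalues or singular continuous spectrum; see Donnelly--Garofalo \cite{DG}, Donnelly \cite{Donnelly}, Kumura \cite{Kumura} and Ito--Skibsted \cite{IS}. In the opposite direction, the closest geometric result is that of Jitomirskaya--Liu \cite{JL1}. They embed any countable set of eigenvalues, using rotationally symmetric metrics whose radial curvature decays slightly more slowly than $r^{-1}$. The absolutely continuous spectrum of their flat-ended examples is still $[0,\infty)$. They conjecture that there are no positive eigenvalues when the radial curvature is $o(r^{-1})$. Radial curvature presupposes geodesic polar coordinates near infinity, which we do not claim for our surfaces. Theorem~\ref{main} does show that no statement of this kind can rest on curvature decay and Euclidean asymptotics alone.

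Embedded eigenvalues have recently been found under nonnegative sectional curvature \cite{pos}, and embedded singular continuous spectrum on asymptotically hyperbolic manifolds in \cite{JL2}. Examples without absolutely continuous spectrum were known in quite different geometries: manifolds with a pole whose curvature tends to $-\infty$ \cite{DL}, and generic metrics in a class of metrics on the cylinder \cite{Simon96}. For Schr\"odinger operators with decaying potentials, Becker--Yang \cite{BY} have recently disproved Simon's $L^2$ conjecture by producing pure point spectrum. That is the closest analytic antecedent of Theorem~\ref{main}, although we use no result from it.

Several of our tools are standard. The expansion in Section~\ref{sec:quasi} is an adiabatic expansion to all orders, as in Nenciu \cite{Nenciu}, and it ends in quasimodes concentrated on stable geodesics, as in Ralston \cite{Ralston}. We discard a small set of energies at each scale to get polynomial resolvent bounds, a device familiar from multiscale analysis \cite{FS} and used in scattering by Lafontaine--Spence--Wunsch \cite{LSW}. The last step is the argument of Simon--Wolff \cite{SW}, in the form for non-negative perturbations due to Howland \cite{Howland} and Combes--Hislop \cite{CH}.

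\medskip

The paper has four parts. The next section explains the geometry informally. In Part 2 we construct a single `mirror' and the quasimodes which it carries. In Part 3 we assemble a sequence of mirrors and invert $\Delta_g-E$ on compactly supported functions for almost every $E$. Part 4 contains the proofs of Theorem~\ref{main} and Corollary~\ref{waves}.

\section{Geometric motivation}\label{sec:mot}

Nothing in this section is needed for the proofs.

\subsection{What must be reflected}
A wave of bounded frequency produced in a disc of radius $N^{1/2}$ has, up to negligible errors, only angular momenta $|\ell|\leq N/4$. We want to surround the disc by a weak perturbation which sends such waves back with error $O(N^{-\infty})$, at all frequencies at once. This cannot be done by reflecting all the relevant geodesics, since a minimizing ray always escapes. The wave must first be moved away from the escaping rays.

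\subsection{Channels}
At radius $r$, the transverse energies of the modes $\ell$ and $\ell\pm N$ differ by about $N^2/r^2$. This is much larger than the rate $1/r$ at which the geometry changes, provided $r\ll N^2$. So if we switch on a corrugation with $N$ periods just before $r=N^2$, each mode follows the lowest Floquet band adiabatically. A corrugation of height slightly above $N^{-2}$ is enough to keep the band isolated for all larger $r$, and its curvature is only slightly above $r^{-2}$. By the time $r$ is a high power $t=N^T$, the wave is concentrated on $N$ stable radial geodesics. These channels can now be bent at will, because any construction with polynomial bounds in $N$ at scale $t$ costs curvature $N^C/t^2\leq t^{-2+\ep}$.

\subsection{Closing up}
The reflected wave crosses the disc and meets the mirror again, so it must return with the same low angular momenta. We arrange this by joining the channel at angle $\theta$ to the channel at angle $-\theta$, using nested arcs of \emph{exactly equal length}. Then $\cos\ell\theta$ and $\sin\ell\theta$ see a Neumann and a Dirichlet wall respectively, and each returns as a multiple of itself. The loss is smaller than every power of $N$, while the mirror has polynomial size. Hence what leaks through one mirror can be caught by the next, with summable errors.

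\part{Machinery}

\section{The mirror}\label{sec:mirror}

Throughout, $N$ is a large even integer and
$$
\theta_j=(2j-1)\pi/N,\qquad j\in\mathbb Z .
$$
We fix smooth functions $\zeta,\chi:\RR\to[0,1]$, with $\zeta=1$ on $(-\infty,1]$ and $\zeta=0$ on $[2,\infty)$, and with $\chi$ even, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. Constants denoted $C$ or $c$ are independent of $N$.

\subsection{Nested curves of equal length}

\begin{lemma}\label{curves}
There are constants $L>5$ and $p\in\mathbb N$ such that, for all large $N$, there exist smooth unit speed curves $c_j:[0,2L]\to\CC$, $1\leq j\leq N/2$, with the following properties.
\begin{itemize}
\item[(i)] $c_j(s)=se^{i\theta_j}$ for $s\leq3$, $c_j(2L-s)=\overline{c_j(s)}$, and $3\leq|c_j(s)|\leq9$ for $3\leq s\leq2L-3$.
\item[(ii)] $|c_j^{(m+1)}|\leq C_mN^{pm}$ for all $m\geq1$.
\item[(iii)] The maps $(s,x)\mapsto c_j(s)+ixc_j'(s)$, defined for $\frac12\leq s\leq2L-\frac12$ and $|x|\leq N^{-p}$, are embeddings with disjoint images.
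\end{itemize}
\end{lemma}

\begin{proof}
Fix a smooth convex arc $\Gamma\subset[0,1]^2$ from $(0,1)$ to $(1,0)$ which is horizontal near its first endpoint, vertical near its second, and transverse to the rays from the origin. In the $(r,\theta)$ plane, follow the line $\theta=\theta_j$ from $r=0$ to $r=5$, and then the arc $(5,0)+\theta_j\Gamma$. This gives a smooth curve in $\CC$ which ends on the positive real axis, along an arc of a circle about the origin. The $N/2$ curves so obtained are disjoint away from the origin, and their lengths are less than an absolute constant $L$.

To equalize the lengths, replace the portion $3\leq r\leq4$ of the $j$th curve by the graph
$$
\theta=\theta_j+\kappa_jN^{-2}\chi(2r-7)\sin(N^3r),\qquad 0\leq\kappa_j\leq1 .
$$
For $\kappa_j=1$ this graph has length at least $cN$. By continuity we can choose $\kappa_j$ so that the whole curve has length exactly $L$. Parametrize it by arc length and continue it by reflection in the real axis. This gives (i).

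The $m$th derivative of the unit tangent is $O(N^{4m})$. Moreover, two points of the curves lying in $r\geq\frac12$, at distance $d\leq c/N$ from each other, belong to the same curve and are joined by a subarc of length at most $CNd$. If two normal segments of length $N^{-6}$ met, their feet would therefore be joined by a subarc of length $O(N^{-5})$. This is impossible for distinct feet, since the curvature is $O(N^4)$. So (ii) and (iii) hold with $p=6$.
\end{proof}

\subsection{The model metric}
We may assume $\ep<1$. Put $\eta=\ep/4$, and fix an integer $T$ with
\begin{equation}\label{T}
T\geq2p+4,\qquad T\geq2(p+1)/\ep .
\end{equation}
The scales attached to $N$ are
\begin{equation}\label{scales}
h=N^{-\eta},\qquad a=N^{2-\eta},\qquad t=N^T,\qquad s_*=Lt,\qquad d=tN^{-p-1}.
\end{equation}
Here $h$ is the adiabatic parameter, $a$ and $t$ are the inner and outer radii of the mirror, and $d$ is the width of the channels.

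Let $\rho_0$ be smooth and nondecreasing, with $\rho_0(s)=s$ for $s\leq1$ and $\rho_0$ constant for $s\geq2$. Set
$$
\rho(s)=t\rho_0(s/t),\qquad b(s)=1-\zeta(s/a-1),\qquad V(s,\theta)=-N^{2\eta-2}\,b(s)^2\cos^2(N\theta/2).
$$
Thus $b=0$ for $s\leq2a$ and $b=1$ for $s\geq3a$. The \emph{model metric} on $(0,s_*]\times S^1$ is
\begin{equation}\label{model}
G=(1+V)\big(ds^2+\rho(s)^2d\theta^2\big).
\end{equation}
For $s\leq t$ it is $(1+V)g_0$ in polar coordinates. For $s\geq2t$ it is independent of $s$.

Near $\theta=\theta_j$, and for $s\geq t/2$, we use the coordinate $x=\rho(s)(\theta-\theta_j)$. Then
\begin{equation}\label{model-x}
G=\Big(1-N^{2\eta-2}\sin^2\frac{Nx}{2\rho}\Big)\Big(ds^2+\big(dx-\frac{\rho'}{\rho}\,x\,ds\big)^2\Big).
\end{equation}
We extend \eqref{model-x} to the strip $S=\{t/2\leq s\leq2s_*-t/2,\ |x|\leq d\}$ by requiring invariance under $s\mapsto2s_*-s$.

\subsection{Transplanting the channels}
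Let $\gamma_j(s)=tc_j(s/t)$. Define $\Psi_j:S\to\CC$, for $1\leq j\leq N/2$, by
$$
\Psi_j(s,x)=\gamma_j(s)+ix\gamma_j'(s)+\zeta(s/t)\,se^{i\theta_j}\Big(e^{ix/s}-1-\frac{ix}{s}\Big),\qquad s\leq s_*,
$$
and $\Psi_j(2s_*-s,x)=\overline{\Psi_j(s,x)}$. By Lemma~\ref{curves}(i), $\Psi_j=\gamma_j+ix\gamma_j'$ on both sides of $s=s_*$, so $\Psi_j$ is smooth. For $s\leq t$ it is the polar coordinate map $se^{i\theta}$. The last term in its definition is $O(x^2/t)$, with differential $O(|x|/t)$, and it occurs only where $\gamma_j$ is a radial segment. So by Lemma~\ref{curves}(iii) the $\Psi_j$ are embeddings with disjoint images, for large $N$.

\begin{defn}\label{mirror-def}
Let $g'=\big(1+\zeta(r/t)V(r,\theta)\big)g_0$. The \emph{mirror} $g^N$ is the metric on $\RR^2$ which equals
$$
g'+\chi(x/d)\big((\Psi_j)_*G-g'\big)\quad\text{on }\Psi_j(S),
$$
and equals $g'$ elsewhere.
\end{defn}

The difference $(\Psi_j)_*G-g'$ vanishes for $s\leq t$ and for $s\geq2s_*-t$, so $g^N$ is smooth. It is invariant under complex conjugation. It coincides with the model metric on the disc $r\leq t$ and on the \emph{channels} $\Psi_j(\{|x|\leq d/2\})$.

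\begin{lemma}\label{mirror-bounds}
The tensor $g^N-g_0$ is supported in $2a\leq r\leq10t$, and
$$
|g^N-g_0|\leq C/N,\qquad |\pa g^N|^2+|\pa^2g^N|\leq Cr^{-2+\ep}.
$$
\end{lemma}

\begin{proof}
For $|\alpha|\leq2$ we have $|\pa^\alpha(g'-g_0)|\leq CN^{2\eta-2}(N/r)^{|\alpha|}$. Since $N\leq r$ on the support of $V$, and $2\eta\leq\ep$, the bounds hold for $g'$.

On $S$, the metrics $G$, $\Psi_j^*g'$ and $\Psi_j^*g_0$ each differ from $ds^2+dx^2$ by a tensor whose derivatives of order $m$ are $O(N^{-1}d^{-m})$. For $G$ this follows from \eqref{model-x}. For the other two it follows from Lemma~\ref{curves}(ii), because $d$ is $1/N$ times the scale $tN^{-p}$ on which $\gamma_j$ varies. The derivatives of order $m\geq1$ of $\Psi_j$ and of its inverse are $O(d^{1-m})$. Hence $|\pa^\alpha(g^N-g_0)|\leq CN^{-1}d^{-|\alpha|}$ on $\Psi_j(S)$. There $r$ is comparable to $t$, and $d\geq t^{1-\ep/2}$ by \eqref{T}.
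\end{proof}

\section{The transverse operator}\label{sec:trans}

In this section and the next, $k$ ranges over a fixed compact subset of $(0,\infty)$, and $\ell$ is an integer with $0\leq\ell\leq N/4$. All estimates are uniform in $k$, $\ell$, $N$ and $s\in[a,s_*]$.

\subsection{Rescaling}
Writing $u=\rho^{-1/2}w$, we find
\begin{equation}\label{reduced}
-(1+V)\rho^{1/2}(\Delta_G-k^2)u=\pa_s^2w+\Big(k^2+Q-\frac{P}{h\rho}\Big)w,\qquad Q=-\frac{(\rho^{1/2})''}{\rho^{1/2}},
\end{equation}
where $P=h\rho(-\rho^{-2}\pa_\theta^2-k^2V)$. Put
$$
\mu=\frac\rho a\geq1,\qquad D=\frac1{N\sqrt\mu}\,\pa_\theta,\qquad X=\sqrt\mu\,\cos\frac{N\theta}2 .
$$
By \eqref{scales},
\begin{equation}\label{P}
P=-D^2+k^2b^2X^2,\qquad [D,X]=-\tfrac12\sin(N\theta/2).
\end{equation}
We let $P=P(s)$ act on the Floquet space
$$
\cH_\ell=\{f\in L^2(S^1,d\theta/2\pi):\ f(\theta+2\pi/N)=e^{2\pi i\ell/N}f(\theta)\}.
$$
It commutes with the conjugation $f(\theta)\mapsto\overline{f(-\theta)}$, which preserves $\cH_\ell$.

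\begin{lemma}\label{gap}
The lowest eigenvalue $e(s)$ of $P(s)$ on $\cH_\ell$ is simple and at most $C$. Its distance from the rest of the spectrum is at least $c>0$.
\end{lemma}

\begin{proof}
In the variable $y=N\theta/2$ we have $4\mu P=-\pa_y^2+\nu^2\cos^2y$, with $\nu=2kb\mu$. The boundary condition is $f(y+\pi)=e^{i\pi\beta}f(y)$, with $\beta=2\ell/N\in[0,\frac12]$. For such $\beta$ the lowest Floquet eigenvalue is simple \cite[\S XIII.16]{RS}. By continuity the first gap is bounded below when $(\beta,\nu)$ lies in a compact set.

As $\nu\to\infty$, the first two eigenvalues on $[0,\pi]$ with either Dirichlet or Neumann conditions are $\nu(1+o(1))$ and $\nu(3+o(1))$. This is the harmonic approximation at the single well $y=\pi/2$. By bracketing, the same asymptotics hold for the Floquet eigenvalues, uniformly in $\beta$. So the lowest eigenvalue of $4\mu P$ is at most $C(1+\nu)$, and the gap is at least $c(1+\nu)$. Finally $1+\nu$ is comparable to $\mu$, since $b=1$ when $\mu\geq3$.
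\end{proof}

\subsection{Symbolic estimates}
For functions on $S^1$ we use the norms
$$
\|f\|_m=\sum_{i+j\leq m}\|X^iD^jf\|_{L^2},
$$
which depend on $s$. They satisfy the uniform elliptic estimate
\begin{equation}\label{elliptic}
\|f\|_{m+2}\leq C_m\big(\|Pf\|_m+\|f\|_0\big).
\end{equation}
To see this, suppose first that $\mu\leq3$. Then $X$ and its $D$-derivatives are bounded, and \eqref{elliptic} is the usual estimate for $D^2$. If $\mu\geq3$ then $b=1$, so $\|Df\|^2+k^2\|Xf\|^2=\ang{Pf,f}$. By \eqref{P},
$$
\|Pf\|^2=\|D^2f\|^2+2k^2\|XDf\|^2+k^4\|X^2f\|^2+O(\|Df\|\,\|Xf\|).
$$
This gives the case $m=0$. The commutator of $P$ with a monomial of degree $m$ in $X$ and $D$ is a combination, with bounded coefficients, of monomials of degree at most $m$. The general case follows by induction.

Let $\eth=\rho\,\pa_s$. We write $f=O_\Sigma(h^j)$, for a smooth function $f$ of $s$ with values in $\cH_\ell$, if
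$$
\|\eth^if(s)\|_m\leq C_{i,m}h^j\qquad\text{for all }i,m .
$$
The same notation is used for scalar functions of $s$. The functions $b$, $\rho'$ and $\rho^2Q$ are $O_\Sigma(1)$, and $\eth\mu=\rho'\mu$. Hence $\|(\eth^iP)f\|_m\leq C_{i,m}\|f\|_{m+2}$.

Choose a normalized ground state $\phi(s)$ of $P(s)$, smooth in $s$, with
\begin{equation}\label{phi}
\phi(s,-\theta)=\overline{\phi(s,\theta)},\qquad \phi=e^{i\ell\theta}\ \text{ for }s\leq2a .
\end{equation}
This is possible by Lemma~\ref{gap}. For $s\geq2t$, both $\phi$ and $e$ are independent of $s$.

\begin{lemma}\label{inverse}
The functions $e$ and $\phi$ are $O_\Sigma(1)$. If $f=O_\Sigma(h^j)$ is orthogonal to $\phi$ for each $s$, then the solution $v\perp\phi$ of $(P-e)v=f$ is $O_\Sigma(h^j)$.
\end{lemma}

\begin{proof}
Lemma~\ref{gap} and \eqref{elliptic} give $\|\phi\|_m\leq C_m$. They also give, for every $v$,
\begin{equation}\label{apriori}
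\|v\|_{m+2}\leq C_m\big(\|(P-e)v\|_m+|\ang{v,\phi}|\big).
\end{equation}
Apply $\eth^i$ to $(P-e)\phi=0$. Pairing the result with $\phi$ bounds $\eth^ie$ in terms of lower derivatives. The number $\ang{\eth^i\phi,\phi}$ is real by \eqref{phi}, so differentiating $\|\phi\|^2=1$ bounds it in terms of lower derivatives too. Now \eqref{apriori} bounds $\eth^i\phi$, and the first statement follows by induction on $i$. The second follows in the same way on differentiating $(P-e)v=f$ and $\ang{v,\phi}=0$.
\end{proof}

\section{Quasimodes}\label{sec:quasi}

\subsection{Travelling waves on the model}
We look for approximate solutions of \eqref{reduced} of the form
\begin{equation}\label{ansatz}
w=e^{i\Phi(s)}\psi(s,\theta),\qquad \Phi'=k+\frac{q}{h\rho},\qquad \Phi(a)=0,
\end{equation}
where $q(s)$ may be complex. With $\cD=h\eth+iq$, a direct computation gives
\begin{equation}\label{residual}
\pa_s^2w+\Big(k^2+Q-\frac P{h\rho}\Big)w=-\frac{e^{i\Phi}}{h\rho}\,\cE(\psi,q),
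\end{equation}
where
$$
\cE(\psi,q)=(P+2kq)\psi-hF(\psi,q),\qquad
F(\psi,q)=2ik\,\eth\psi+\cD\Big(\frac1{h^2\rho}\,\cD\psi\Big)+\rho Q\psi .
$$
Since $(h^2\rho)^{-1}\leq N^{3\eta-2}\leq1$, the expression $F$ is linear in $\psi,\eth\psi,\eth^2\psi$ and polynomial in $q,\eth q$, with coefficients which are $O_\Sigma(1)$.

\begin{proposition}\label{adiabatic}
For every $j\geq0$ there are $\psi$ and $q$ with
\begin{equation}\label{induct}
\psi=\phi+O_\Sigma(h),\qquad 2kq=-e+O_\Sigma(h),\qquad \cE(\psi,q)=O_\Sigma(h^{j+1}).
\end{equation}
Moreover $\psi=\phi$ for $s\leq2a$ and for $s\geq2t$, and $q$ is a real constant for $s\geq2t$. If $j\geq1$ and $N$ is large, then $C^{-1}\leq|e^{i\Phi}|\leq C$ on $[a,s_*]$.
\end{proposition}

\begin{proof}
For $j=0$ take $\psi=\phi$ and $2kq=-e$. Suppose that \eqref{induct} holds for some $j$, and write $\cE=\cE(\psi,q)$. Define $q_1$ and $\psi_1\perp\phi$ by
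$$
2kq_1=-\ang{\cE,\phi},\qquad (P-e)\psi_1=-\cE+\ang{\cE,\phi}\phi .
$$
Both are $O_\Sigma(h^{j+1})$ by Lemma~\ref{inverse}. We have
\begin{multline*}
\cE(\psi+\psi_1,q+q_1)=(2kq+e)\psi_1+2kq_1(\psi-\phi+\psi_1)\\
-h\big(F(\psi+\psi_1,q+q_1)-F(\psi,q)\big),
\end{multline*}
and each term on the right is $O_\Sigma(h^{j+2})$. This proves \eqref{induct} for all $j$.

On each of the intervals $s\leq2a$ and $s\geq2t$ the function $\phi$ is independent of $s$. So $\cE(\phi,q)$ is a multiple of $\phi$ there, and $\psi_1$ vanishes at every step. For $s\geq2t$ and real constant $q$, the multiple is the real constant $e+2kq+q^2/(h\rho)$. Hence $q$ remains a real constant there.

For the last statement consider the flux $I(s)=\Im\ang{\pa_sw,w}$. Since $(h\rho)^{-1}\leq h$, we have $I=|e^{i\Phi}|^2(k+O(h))$. As $P$ is symmetric, \eqref{residual} gives $|I'|\leq Ch^j\rho^{-1}|e^{i\Phi}|^2$. Thus $\log I$ varies by at most
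$$
Ch^j\int_a^{s_*}\frac{ds}\rho\leq Ch^j\log N,
$$
which is bounded.
\end{proof}

\subsection{Standing waves on the mirror}
Let $\mathcal B_N$ be the set of $L^2(d\theta)$-normalized multiples of $\cos\ell\theta$, $0\leq\ell\leq N/4$, and of $\sin\ell\theta$, $1\leq\ell\leq N/4$. The next proposition is the precise sense in which $g^N$ reflects these modes.

\begin{proposition}\label{quasimode}
Let $M>0$, and let $N$ be large. For each $Y\in\mathcal B_N$ there is a smooth real function $U_Y$ on $\{r\geq a\}\subset\RR^2$, vanishing for $r\geq10t$, such that
\begin{equation}\label{U-est}
\|U_Y\|_{L^2}\leq Ct^{1/2},\qquad \|(\Delta_{g^N}-k^2)U_Y\|_{L^2}\leq CN^{-M},
\end{equation}
and
\begin{equation}\label{U-form}
U_Y=r^{-1/2}u_Y(r)Y(\theta)\ \text{ for }a\leq r\leq2a,\qquad |u_Y(a)|+|u_Y'(a)|\geq c .
\end{equation}
\end{proposition}

\begin{proof}
Take $w$ from \eqref{ansatz} and Proposition~\ref{adiabatic}, with $j\geq1$ and $\eta j\geq M$. After multiplying it by a constant whose modulus is bounded above and below, we have
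$$
w=e^{i\kappa(s-s_*)}\phi(\theta)\qquad\text{for }s\geq2t,
$$
with $\kappa$ real. Put
$$
u^+=\rho^{-1/2}\Re\frac{w(s,\theta)+w(s,-\theta)}2,\qquad
u^-=\rho^{-1/2}\Im\frac{w(s,\theta)-w(s,-\theta)}{2i}.
$$
The operator $\Delta_G$ is real and commutes with $\theta\mapsto-\theta$. So by \eqref{reduced} and \eqref{residual}, $u^\pm$ satisfy the estimates \eqref{U-est} on the model $[a,s_*]\times S^1$.

For $s\leq2a$ we have $w=f(s)e^{i\ell\theta}$, where $|f|$ is bounded above and below and $f'=(ik+O(h))f$. Thus $u^+=s^{-1/2}\Re f\,\cos\ell\theta$ and $u^-=s^{-1/2}\Im f\,\sin\ell\theta$ there. Up to a constant factor they have the form \eqref{U-form}. For $s\geq2t$, \eqref{phi} gives
\begin{equation}\label{standing}
u^+=\rho^{-1/2}\cos\big(\kappa(s-s_*)\big)\Re\phi,\qquad
u^-=\rho^{-1/2}\sin\big(\kappa(s-s_*)\big)\Im\phi .
\end{equation}

We next cut $u^\pm$ off to the channels. Let $x_j=\rho(s)(\theta-\theta_j)$, and set
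$$
\Theta=\zeta(2s/t)+\big(1-\zeta(2s/t)\big)\sum_{j\bmod N}\chi(2x_j/d).
$$
This function is even in $\theta$. On the support of $d\Theta$ we have $s\geq t/2$ and $|x_j|\geq d/4$ for all $j$. There, by \eqref{T},
$$
|X|\geq c\,(t/a)^{1/2}\,\frac{Nd}{t}\geq cN^{T/2-1-p}\geq cN .
$$
Since $\psi=O_\Sigma(1)$, the $L^2(d\theta)$ norms of $\psi$, $\eth\psi$ and $D\psi$ on this set are $O(N^{-m})$ for every $m$. All other factors in $[\Delta_G,\Theta]u^\pm$ are polynomially bounded in $N$. So $\Theta u^\pm$ also satisfy \eqref{U-est}.

Finally we move $\Theta u^\pm$ to the plane. For $s\leq t$ we use polar coordinates. For $s\geq t$ the support lies in $\bigcup_j\{|x_j|<d/2\}$. We transfer the pieces with $1\leq j\leq N/2$ to the upper half plane by the maps $\Psi_j$, and the remaining pieces to the lower half plane by reflection. These identifications are isometries for $g^N$, and the result is even, respectively odd, under complex conjugation. In the coordinates $(s,x)$ of the $j$th channel it is given on \emph{both} sides of $s=s_*$ by \eqref{standing}, times $\chi(2x/d)$. It is therefore smooth across the real axis. This is the required function $U_Y$.
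\end{proof}

\begin{remark}
The equality of the lengths in Lemma~\ref{curves} is used in the last paragraph: one standing wave \eqref{standing} has to satisfy the reflection condition in every channel.
\end{remark}

\part{Resolvent}

\section{Parametrix construction}\label{sec:par}

\subsection{The surface}
Choose a large even integer $N_1$, and put
$$
N_{n+1}=N_n^{2T+2},\qquad R_n=N_n^{1/2}.
$$
Then $R_{n+1}=N_n^{T+1}$. By Lemma~\ref{mirror-bounds}, $g^{N_n}-g_0$ is supported in the annulus $4R_n<r<R_{n+1}$, and these annuli are disjoint. In the rest of the paper
\begin{equation}\label{g}
g=g_0+\sum_{n\geq1}\big(g^{N_n}-g_0\big),\qquad H=\Delta_g,
\end{equation}
and norms are taken in $L^2(\RR^2,dg)$. By Lemma~\ref{mirror-bounds}, $g$ satisfies \eqref{bounds} with $\delta=1/T$, and $\frac12g_0\leq g\leq2g_0$ if $N_1$ is large. Note that $g$ does not depend on the frequency $k$ or the order $M$ in Part 2.

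Let $H_n$ be the Dirichlet Laplacian of $g$ on the disc $r<R_{n+1}$, and let
$$
Z_n=\big\{E>0:\ \operatorname{dist}(E,\operatorname{spec}H_n)<N_n^{-1}R_{n+1}^{-2}\big\}.
$$
By min-max and comparison with a Euclidean square, $H_n$ has at most $C(1+\Lambda)R_{n+1}^2$ eigenvalues below $\Lambda$. Hence, for every compact interval $J\subset(0,\infty)$,
\begin{equation}\label{Zn}
|Z_n\cap J|\leq C_J/N_n .
\end{equation}

\subsection{One scale}

\begin{proposition}\label{step}
Let $J\subset(0,\infty)$ be a compact interval, and let $M>0$. The following holds for all sufficiently large $n$ and all $E\in J\setminus Z_n$. If $f\in L^2$ is supported in $r\leq R_n$, then there is $\tilde v\in H^2(\RR^2)$, supported in $r\leq R_{n+1}$, with
$$
\|\tilde v\|\leq N_n^{3T+5}\|f\|,\qquad \|(H-E)\tilde v-f\|\leq N_n^{-M}\|f\| .
$$
\end{proposition}

\begin{proof}
Write $N=N_n$, $R=R_n$ and $k=\sqrt E$, and use the scales \eqref{scales}. Let $M'=M+2T+5$. We start from
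$$
v=(H_n-E)^{-1}f,\qquad \|v\|\leq N^{2T+3}\|f\| .
$$
On the annulus $R<r<2a$ the metric is Euclidean and $(H-E)v=0$. There we split $v=v_\lo+v_\hi$, where
$$
v_\lo=\sum_{Y\in\mathcal B_N}r^{-1/2}v_Y(r)Y(\theta)
$$
and $v_\hi$ contains the angular momenta $|\ell|>N/4$. Both parts solve the equation. We shall discard $v_\hi$ and continue $v_\lo$ by quasimodes.

\emph{High modes.} Let $\xi$ be a real radial cutoff supported in $R<r<4R$. Integration by parts gives
$$
\|\nabla(\xi v_\hi)\|^2-E\|\xi v_\hi\|^2=\big\||\nabla\xi|\,v_\hi\big\|^2 .
$$
The angular derivative alone gives $\|\nabla(\xi v_\hi)\|^2\geq(N/256)\|\xi v_\hi\|^2$. If $|\nabla\xi|\leq C/R$ and $N$ is large, it follows that
$$
\|\xi v_\hi\|_{H^1}\leq CN^{-1/2}\|v_\hi\|_{L^2(\operatorname{supp}\xi)} .
$$
Iterating with a finite sequence of nested cutoffs, we obtain
\begin{equation}\label{high}
\|v_\hi\|_{H^1(2R<r<3R)}\leq CN^{-M'}\|v\| .
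\end{equation}

\emph{Low modes.} Let $U_Y$ be given by Proposition~\ref{quasimode}, with $M'$ in place of $M$. Its support lies inside the disc $r<R_{n+1}$, and $g=g^N$ there. Green's formula on $\{r>a\}$ gives
\begin{equation}\label{wronskian}
\big|v_Y(a)u_Y'(a)-v_Y'(a)u_Y(a)\big|=\Big|\int_{r>a}v\,(H-E)U_Y\,dg\Big|\leq CN^{-M'}\|v\| .
\end{equation}
On $[a,a+1]$ the function $v_Y$ solves
$$
y''+\Big(E-\frac{\ell^2-1/4}{r^2}\Big)y=0,
$$
an equation with uniformly bounded coefficients. In particular $|v_Y(a)|+|v_Y'(a)|\leq C\|v\|$. The function $u_Y$ solves the same equation with an error $O(N^{-M'})$ in $L^2$.

By \eqref{U-form} and \eqref{wronskian}, there is a number $c_Y$, with $|c_Y|\leq C\|v\|$, such that the Cauchy data of $v_Y-c_Yu_Y$ at $r=a$ are $O(N^{-M'})\|v\|$. Gronwall's inequality then gives
\begin{equation}\label{low}
\|v_Y-c_Yu_Y\|_{C^1([a,a+1])}\leq CN^{-M'}\|v\| .
\end{equation}

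\emph{Gluing.} Put $U=\sum_Yc_YU_Y$, $\zeta_1=\zeta(r/R-1)$ and $\zeta_2=\zeta(r-a+1)$, and define
$$
\tilde v=\begin{cases}
v,& r\leq2R,\\
v_\lo+\zeta_1v_\hi,& 2R\leq r\leq a,\\
\zeta_2v_\lo+(1-\zeta_2)U,& a\leq r\leq a+1,\\
U,& r\geq a+1 .
\end{cases}
$$
This function is in $H^2$ and is supported in $r\leq10t$. We have
$$
(H-E)\tilde v-f=[H,\zeta_1]v_\hi+[H,\zeta_2](v_\lo-U)+(1-\zeta_2)(H-E)U .
$$
There are at most $N$ elements in $\mathcal B_N$. So \eqref{high}, \eqref{low} and \eqref{U-est} bound the right hand side by $CN^{1-M'}\|v\|\leq CN^{-M-1}\|f\|$. Also $\|\tilde v\|\leq CNt^{1/2}\|v\|$. Both conclusions follow for large $N$.
\end{proof}

\section{Inverting the operator}\label{sec:inv}

Let $\cG$ be the set of $E>0$ which are not eigenvalues of $H$ and which belong to only finitely many $Z_n$. By \eqref{Zn} and the Borel--Cantelli lemma, $(0,\infty)\setminus\cG$ is a Borel set of Lebesgue measure zero.

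\begin{proposition}\label{solve}
Let $E\in\cG$, and let $f\in L^2$ have compact support. There is a unique $u$ in the domain of $H$ with $(H-E)u=f$. It satisfies $\ang z^mu\in L^2$ for every $m$.
\end{proposition}

\begin{proof}
Uniqueness holds because $E$ is not an eigenvalue. It is therefore enough to find, for each $m\geq0$, a solution with $\ang z^mu\in L^2$. Choose
$$
M\geq1+(2T+2)\big(m(T+1)+3T+5\big).
$$
Take $n_0$ so large that $f$ is supported in $r\leq R_{n_0}$ and Proposition~\ref{step} applies at $E$ for all $n\geq n_0$. Starting from $f_{n_0}=f$, let $v_n$ be the function which that proposition associates with $f_n$, and put $f_{n+1}=f_n-(H-E)v_n$. Then $f_{n+1}$ is supported in $r\leq R_{n+1}$, and $\|f_{n+1}\|\leq N_n^{-M}\|f_n\|$. For $n>n_0$,
$$
\|\ang z^mv_n\|\leq(2R_{n+1})^mN_n^{3T+5}N_{n-1}^{-M}\|f\|\leq2^mN_{n-1}^{-1}\|f\| .
$$
So $u=\sum v_n$ converges in $\ang z^{-m}L^2$. Since $f_n\to0$ and $H$ is closed, $(H-E)u=f$.
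\end{proof}

\part{Applications}

\section{Spectral measure and wave propagation}\label{sec:spec}

Proposition~\ref{solve} controls Lebesgue almost every energy. To control the remaining energies we vary the metric on the unit disc. Fix a nonzero $\omega\in C_c^\infty(\{r<1\})$ with $\omega\geq0$, and let
$$
g_\tau=(1+\tau\omega^2)g,\qquad 0\leq\tau\leq1 .
$$
Each $g_\tau$ satisfies \eqref{bounds}. As the dimension is two, its Laplacian is $H_\tau=(1+\tau\omega^2)^{-1}H$, acting on $L^2(dg_\tau)$. Since the area is infinite, $0$ is not an eigenvalue of any $H_\tau$. We shall prove that almost every $g_\tau$ has the properties stated in Theorem~\ref{main}.

\subsection{Spectral averaging}
For $f\in L^2(dg)$, put $f_\tau=(1+\tau\omega^2)^{-1}\omega f$, and let $\sigma_{\tau,f}$ be the spectral measure of $f_\tau$ for $H_\tau$. For $\Im\lambda>0$ consider the compact operator
$$
K(\lambda)=\lambda\,\omega(H-\lambda)^{-1}\omega\qquad\text{on }L^2(dg).
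$$
By the spectral theorem,
$$
\Im\ang{Ky,y}=\Im\lambda\,\|H^{1/2}(H-\lambda)^{-1}\omega y\|^2,
$$
which is nonnegative and vanishes only if $\omega y=0$. It follows from the Fredholm alternative that $1-\tau K(\lambda)$ is invertible for every complex $\tau$ with $\Im\tau\geq0$. For $\tau\in[0,1]$, substitution shows that
\begin{equation}\label{krein}
(H_\tau-\lambda)^{-1}f_\tau=(H-\lambda)^{-1}\omega\,\big(1-\tau K(\lambda)\big)^{-1}f .
\end{equation}

\begin{lemma}\label{average}
If $Z\subset(0,\infty)$ is a Borel set of Lebesgue measure zero, then $\sigma_{\tau,f}(Z)=0$ for almost every $\tau\in[0,1]$.
\end{lemma}

\begin{proof}
Fix $\lambda$, and for $\Im\tau\geq0$ put $y=(1-\tau K)^{-1}f$ and $m(\tau)=\ang{Ky,f}$. Then $m=\ang{Ky,y}-\bar\tau\|Ky\|^2$. Hence
$$
\Im m\geq\Im\tau\,\|Ky\|^2,\qquad |m|\leq\|Ky\|\,\|f\|,
$$
and so $|m(\tau)|\leq\|f\|^2/\Im\tau$. Thus $m$ is a Herglotz function whose representing measure has mass at most $\|f\|^2$. It is continuous up to the real axis, so $\int_0^1\Im m(\tau)\,d\tau\leq\pi\|f\|^2$.

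On the other hand, for $\tau\in[0,1]$, \eqref{krein} gives
$$
\Im m(\tau)=\Im\int\frac{\lambda}{E-\lambda}\,d\sigma_{\tau,f}(E)=\int\frac{\Im\lambda}{|E-\lambda|^2}\,E\,d\sigma_{\tau,f}(E).
$$
So the measure $\int_0^1E\,d\sigma_{\tau,f}(E)\,d\tau$ has a bounded Poisson integral. It is therefore absolutely continuous, which proves the lemma.
\end{proof}

\subsection{Completeness of the eigenfunctions}

\begin{lemma}\label{good}
For every $\tau\in[0,1]$ and every $f$, the restriction of $\sigma_{\tau,f}$ to $\cG$ is carried by the eigenvalues of $H_\tau$.
\end{lemma}

\begin{proof}
Let $E\in\cG$. By Proposition~\ref{solve} and the closed graph theorem, $A=(H-E)^{-1}\omega$ is a bounded operator. For $\lambda=E+i\gamma$, $\gamma\neq0$, we have
$$
(H-\lambda)^{-1}\omega=(H-E)(H-\lambda)^{-1}A .
$$
This has norm at most $\|A\|$, and converges strongly to $A$ as $\gamma\to0$. By the resolvent identity, $\omega(H-\lambda)^{-1}\omega$ is Lipschitz in $\gamma>0$, with constant $\|A\|^2$. Hence $K(E+i\gamma)$ converges in norm to the compact operator $K(E)=E\omega A$.

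Suppose that $1-\tau K(E)$ is not invertible. Then $y=\tau E\omega Ay$ for some $y\neq0$. The function $u=Ay$ is nonzero and satisfies $(H-E)u=\tau E\omega^2u$. So $E$ is an eigenvalue of $H_\tau$.

Suppose instead that $1-\tau K(E)$ is invertible. Then \eqref{krein} stays bounded as $\gamma\downarrow0$, which means that
$$
\int\frac{d\sigma_{\tau,f}(E')}{(E'-E)^2}<\infty .
$$
For any finite measure $\sigma$ on $\RR$, the set of $E$ at which this integral is finite is $\sigma$-null. Indeed, finiteness forces $\sigma([E-\gamma,E+\gamma])=o(\gamma)$, which fails $\sigma$-almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\mathcal F$ be a countable dense subset of $L^2(dg)$. By Lemma~\ref{average}, for almost every $\tau$ all the measures $\sigma_{\tau,f}$, $f\in\mathcal F$, are carried by $\cG$. Fix such a $\tau$. By Lemma~\ref{good}, each $f_\tau$ lies in the closed span $\mathcal P$ of the eigenfunctions of $H_\tau$ with eigenvalue in $\cG$.

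Let $v$ be orthogonal to $\mathcal P$. Then $W(s,\cdot)=e^{-s\sqrt{H_\tau}}v$ is also orthogonal to $\mathcal P$ for every $s>0$, and so it vanishes on the open set $\{\omega>0\}$. But $W$ solves the elliptic equation $(\pa_s^2-H_\tau)W=0$ on $(0,\infty)\times\RR^2$. By unique continuation \cite{Aronszajn}, $W=0$, and hence $v=0$. So $\mathcal P=L^2(dg_\tau)$. Thus $H_\tau$ has an orthonormal basis of eigenfunctions, and all its eigenvalues lie in $\cG$.

If $H_\tau u=Eu$, then $(H-E)u=\tau E\omega^2u$ has compact support. By Proposition~\ref{solve}, $\ang z^mu\in L^2$ for all $m$. The metric is uniformly elliptic and uniformly Lipschitz, so interior estimates on unit discs turn this into pointwise decay.

Finally, the surface contains Euclidean discs of arbitrarily large radius. Cutting off plane waves in these discs shows that $\operatorname{spec}H_\tau=[0,\infty)$. The spectrum is the closure of the set of eigenvalues, so the eigenvalues are dense in $[0,\infty)$. Renaming $g_\tau$ as $g$ completes the proof.
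\end{proof}

\begin{proof}[Proof of Corollary~\ref{waves}]
For a finite linear combination of eigenmodes both statements are clear, since each eigenfunction lies in $H^1$. By Theorem~\ref{main}, such combinations are dense in the energy space and in $L^2$. The two evolutions preserve the respective norms, so the approximation is uniform in time.
\end{proof}

\end{document}
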